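\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Global stability of the plane flow past an obstacle]
{Global asymptotic stability of the plane Navier-Stokes flow past an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at small Reynolds number, the steady flow of Finn and Smith past a planar obstacle attracts every perturbation of finite energy. No smallness, symmetry or localization of the perturbation is assumed. The same flow attracts every solution of finite energy relative to the uniform stream, which solves Finn's starting problem in two dimensions. The convergence holds uniformly and in the Dirichlet norm, and the bound on the Reynolds number depends only on the obstacle.
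\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal O\subset\R^2$ be the closure of a smooth, bounded, simply connected domain containing the origin, and let $\Omega=\R^2\setminus\mathcal O$. A viscous fluid streaming past $\mathcal O$ obeys
\begin{equation}\label{NS}
\begin{cases}
u_t-\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \Div u=0 &\text{in }\Omega\times(0,\infty),\\
u|_{\partial\Omega}=0,\quad u\to\lambda e_1\ \text{ as }|x|\to\infty,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $\lambda>0$ is the Reynolds number.

Finn and Smith \cite{FS} proved the following (see also \cite{KR}). There are $\lambda_0,C_0>0$, depending only on $\mathcal O$, such that for $0<\lambda<\lambda_0$ the system has a smooth steady solution $(U_\lambda,P_\lambda)$ with
\begin{equation}\label{FS}
|U_\lambda(x)-\lambda e_1|\le\frac{C_0\lambda}{|\log\lambda|}
\begin{cases}\log\big(2/|\lambda x|\big),&|\lambda x|\le1,\\
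|\lambda x|^{-1/2},&|\lambda x|>1.\end{cases}
\end{equation}
By the far-field estimates of Smith \cite{Sm} (see \cite[Section XII.8]{Ga}), for fixed $\lambda$ and every $\gamma>0$,
\begin{equation}\label{Smith}
|\nabla U_\lambda(x)|=O(|x|^{-1+\gamma})\quad\text{as }|x|\to\infty .
\end{equation}
We use no other estimates for $U_\lambda$. Korobkov and Ren \cite{KR} showed that, for small $\lambda$, it is the only steady solution with finite Dirichlet integral.

Two classical questions concern the dynamics. Is the steady flow stable? And is it reached when the body is accelerated from rest? The second is Finn's starting problem \cite{Fi}. In three dimensions, Heywood \cite{He} proved stability by the energy method. Galdi, Heywood and Shibata \cite{GHS} solved the starting problem, and Hishida and Maremonti \cite{HM} allowed large initial motions.

In the plane, the Hardy inequality behind the energy method fails, and $U_\lambda-\lambda e_1$ decays only like $|x|^{-1/2}$ in the wake. The closest earlier result is due to Maekawa \cite{Ma}, who proved that $U_\lambda$ is asymptotically stable under small, well-localized perturbations. For forced flows in the whole plane, stability under small $L^2$ perturbations was obtained very recently in \cite{WP}. Exterior flows at rest at infinity are treated in \cite{GM,Gu,Hi}. To our knowledge, neither the stability of $U_\lambda$ under general $L^2$ perturbations nor the planar starting problem has been settled. We settle both, for data of any size.

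Our starting point is the work of Li, Zhang and Zhang \cite{LZZ} on Landau solutions, which builds on Karch and Pilarczyk \cite{KP}. They test the equation for a perturbation $w$ with the multiplier $|w|^{p-2}w$, which is not divergence free. They absorb the critical background flow by Hardy's inequality, and they control the resulting pressure term by the boundedness of Riesz transforms with $A_p$ weights. We apply this scheme with the multiplier $\varphi(x_1)w$, where $\varphi$ decreases downstream. The stream then produces the positive term $\int|\varphi'||w|^2$, which supplies the missing Hardy inequality, and $1/\varphi$ is dominated by an $A_2$ weight. To reach large data, we let the weight and the background flow vary with a length scale chosen from the solution.

We work with the usual solutions. Let $L^2_\sigma(\Omega)$ and $\V$ be the closures in $L^2$ and $H^1$ of the solenoidal fields in $C_c^\infty(\Omega)$. Let $\overline U$ be either $U_\lambda$, or a smooth solenoidal field $E_\lambda$ that vanishes near $\mathcal O$ and equals $\lambda e_1$ for large $|x|$. For $u_0\in\overline U+L^2_\sigma(\Omega)$, the two-dimensional energy method (see \cite{Te}) gives a unique global weak solution with
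\begin{equation}\label{class}
u-\overline U\in C([0,\infty);L^2_\sigma(\Omega))\cap L^2_{loc}([0,\infty);\V),\qquad u_t\in L^2_{loc}([0,\infty);\V').
\end{equation}
Moreover $u-\overline U\in C((0,\infty);\V)\cap L^2_{loc}((0,\infty);H^2(\Omega))$.

\subsection{Perturbations of finite energy}

The first result is a stability estimate that is linear in the initial energy. We write $x_1^+=\max(x_1,0)$.

\begin{theorem}\label{T1}
There are $\lambda_*,C>0$, depending only on $\mathcal O$, with the following property. For $0<\lambda<\lambda_*$ and every $w_0\in L^2_\sigma(\Omega)$, the solution of \eqref{NS} with $u_0=U_\lambda+w_0$ satisfies
\[
\sup_{t\ge0}\int_\Omega\frac{|u-U_\lambda|^2}{(1+\lambda x_1^+)^{3/4}}\,dx
+\int_0^\infty\!\!\int_\Omega\frac{|\nabla(u-U_\lambda)|^2}{(1+\lambda x_1^+)^{3/4}}\,dx\,dt
\le C\|w_0\|_{L^2}^2 .
\]
\end{theorem}

\begin{theorem}\label{T2}
Under the same assumptions,
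\begin{equation}\label{conv}
\lim_{t\to\infty}\Big(\|u(t)-U_\lambda\|_{L^\infty(\Omega)}+\|\nabla(u(t)-U_\lambda)\|_{L^2(\Omega)}\Big)=0 .
\end{equation}
\end{theorem}

\subsection{The starting problem}

The steady wake has infinite energy, so a flow started from rest is not covered by Theorem \ref{T2}.

\begin{theorem}\label{T3}
Let $0<\lambda<\lambda_*$. For every $u_0\in E_\lambda+L^2_\sigma(\Omega)$, the solution of \eqref{NS} satisfies \eqref{conv}.
\end{theorem}

\begin{remark}
In Finn's problem $u_0=0$, and the velocity at infinity is $\lambda\alpha(t)e_1$, where $\alpha\in C^1$, $\alpha(0)=0$ and $\alpha(t)=1$ for $t\ge t_0$. Then $u-\alpha E_\lambda$ has finite energy, so Theorem \ref{T3} applies from time $t_0$. Thus $U_\lambda$ is attained for every such acceleration.
\end{remark}

\begin{remark}
We obtain no rate in \eqref{conv}, and Theorem \ref{T2} does not assert convergence in the unweighted $L^2$ norm.
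\end{remark}

Several ingredients have precedents. A monotone weight yields a positive term in Kato's smoothing estimate \cite{Ka}, and Muckenhoupt weights were used for the Oseen system in \cite{FSo}. The correction $h$ in Lemma \ref{energy} is a version of Wolf's harmonic pressure \cite{Wo}. Gallay and Maekawa \cite{GM} compare a large solution with a background that has already diffused.

\medskip
\textbf{Scheme of the proof and organization of the paper.}
In Section \ref{S2} we split the steady flow into an explicit wake and an $L^2$ remainder, and construct a family of background flows. In Section \ref{S3} we prove a weighted energy inequality at a scale $L$, valid when the strips $\{|x_1|\le R\}$, $R\ge L$, carry energy at most a small multiple of $R$. A large $L$ creates a small source term. It is needed only when the dissipation pays for this term, and Theorem \ref{T1} follows. In Section \ref{S4} we control the far wake through the vorticity and prove Theorems \ref{T2} and \ref{T3}.

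\medskip
\textbf{Notations.}

$\bullet$ Solutions of \eqref{NS} and elements of $\V$ are extended by zero to the obstacle. Integrals, norms $\|\cdot\|_p$ and products $(\cdot,\cdot)$ refer to $\R^2$ unless stated otherwise. We put $\|f\|_{L^2(\nu)}^2=\int\nu|f|^2$.

$\bullet$ $\PP$ is the Leray projector of $\R^2$, $B_R=\{|x|<R\}$, $\jx=1+|x|$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

$\bullet$ The components of $w$ are $w^{(1)},w^{(2)}$, and $(\Div\Theta)^{(i)}=\partial_j\Theta_{ij}$.

$\bullet$ $A\ls B$ means $A\le CB$. In Sections \ref{S2} and \ref{S3}, $C$ depends only on $\mathcal O$ and on the exponents involved.

\section{The background flows}\label{S2}

We replace $x,t,u$ by $\lambda x,\lambda^2t,u/\lambda$, which preserves the energy. The velocity at infinity is now $e_1$, and the obstacle $K=\lambda\mathcal O$ satisfies $B_{c_0\lambda}\subset K\subset B_{1/8}$ for some $c_0>0$. We write $\Omega=\R^2\setminus K$ and denote the steady solution by $(U,P)$. Put
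\[
\delta=|\log\lambda|^{-1},\qquad V=U-e_1 ,
\]
and assume throughout that $\delta$ is small. By \eqref{FS} and interior estimates for the Stokes system,
\begin{equation}\label{V}
|V|\ls\delta\log(2/|x|)\ \text{ in }B_1,\qquad |\nabla^kV|\ls\delta\jx^{-1/2}\ \text{ for }|x|\ge\tfrac14,\ k\ge0.
\end{equation}
If $w\in\V$, then $w=0$ on $B_{c_0\lambda}$. Integrating its circular means in the radius and using the Poincar\'e-Sobolev inequality gives
\begin{equation}\label{cap}
\|w\|_{L^4(B_1)}^2\ls\delta^{-1}\|\nabla w\|_{L^2(B_1)}^2 .
\end{equation}

Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. For a solenoidal field $\zeta=\nabla^\perp\psi$ on $\R^2$, with $\int_{B_1}\psi=0$, put
\[
S\zeta=\nabla^\perp(\chi\psi).
\]
Then $\|S\zeta\|_{W^{k,p}}\ls\|\zeta\|_{W^{k,p}(B_1)}$. The field $(I-S)\zeta$ is solenoidal, vanishes on $B_{1/2}$ and equals $\zeta$ outside $B_1$.

Let $z_0=(I-S)V$ and normalize $P(e_1)=0$. By \eqref{V}, $|\nabla^kz_0|\ls\delta\jx^{-1/2}$. The field
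\[
g_0=(\partial_1-\Delta)z_0+\Div(z_0\otimes z_0)+\nabla\big((1-\chi)P\big)
\]
is smooth, supported in $B_1$ and of size $O(\delta)$. Put $F=\int g_0$, so that $|F|\ls\delta$, and define for $\tau\ge1$
\[
f_\tau(x)=\frac{F}{4\pi\tau}\,e^{-|x-\tau e_1|^2/4\tau},\qquad Z_\tau=\int_\tau^\infty\PP f_{\tau'}\,d\tau'.
\]

\begin{lemma}\label{LZ}
We have $(\partial_1-\Delta)Z_\tau=\PP f_\tau=-\partial_\tau Z_\tau$, $\ |Z_1^{(2)}|\ls\delta\jx^{-1}$, and
\begin{equation}\label{Z}
|\nabla^kZ_\tau|\ls\delta(\tau+|x_1|+x_2^2)^{-\frac{1+k}2},\qquad
|Z_\tau|\ls\frac{\delta}{\tau+|x|}\ \text{ if }x_1\le\frac\tau2 .
\end{equation}
\end{lemma}

\begin{proof}
The identities follow from $\partial_\tau f_\tau=(\Delta-\partial_1)f_\tau$. To get \eqref{Z}, integrate the standard kernel bound
\[
|\nabla^k\PP f_{\tau'}|\ls\delta(|x-\tau'e_1|^2+\tau')^{-1-k/2}.
\]
Here we use $(x_1-\tau')^2+\tau'\gtrsim|x_1|$, and $|x-\tau'e_1|\gtrsim\tau'+|x|$ when $x_1\le\tau'/2$. Finally let $\Psi_\tau=\Delta^{-1}\curl f_\tau$. Then $(\PP f_\tau)^{(2)}=\partial_1\Psi_\tau=\curl f_\tau-\partial_\tau\Psi_\tau$. Hence $Z_1^{(2)}=\curl Z_1+\Psi_1=O(\delta\jx^{-1})$.
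\end{proof}

The next proof uses the classical multiplier bounds for the Oseen system; compare \cite[Chapters VII and XII]{Ga}.

\begin{lemma}\label{LW}
There is a tensor $\Theta$ such that $(\partial_1-\Delta)z_0=\PP(f_1+\Div\Theta)$ and, for $p>3$,
\[
\|\Theta\|_2+\|z_0-Z_1\|_2+\|\nabla z_0\|_2+\|z_0\|_p\ls\delta .
\]
Moreover $|z_0|\ls\delta(1+|x_1|)^{-1}$ for $x_1\le0$.
\end{lemma}

\begin{proof}
Write $z=z_0$, $Z=Z_1$ and $W=z-Z$. As $g_0-f_1$ has mean zero, $H=\nabla\Delta^{-1}(g_0-f_1)$ is $O(\delta\jx^{-2})$. Put $\Theta=H-z\otimes z$. Then
\[
\widehat W=\frac{\xi^\perp\,(\xi^\perp\cdot i\widehat\Theta\xi)}{|\xi|^2(|\xi|^2+i\xi_1)} .
\]
Indeed, by the bounds below the right side defines a field in a sum of $L^p$ spaces, $p<\infty$. Its difference from $W$ has spectrum in $\{0\}$, so it is a polynomial and must vanish.

Every monomial in the numerator contains $\xi_1$, except the one that sends $\Theta_{12}$ to $W^{(1)}$. By the Marcinkiewicz theorem, $\xi_1/(|\xi|^2+i\xi_1)$ is an $L^p$ multiplier for $1<p<\infty$. The kernel of $\xi_2/(|\xi|^2+i\xi_1)$ is $O((|x_1|+x_2^2)^{-1})$, so it lies in weak $L^{3/2}$. Therefore
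\[
W=\mathcal M_0\Theta+e_1\mathcal M_1\Theta_{12},\qquad
\mathcal M_0:L^p\to L^p,\qquad \mathcal M_1:L^q\to L^{3q/(3-q)}\quad(1<q<3).
\]

All norms in this paragraph are $O(\delta)$. Since $z\in L^p$ for $p>4$, the fields $\Theta$, $W^{(2)}$ and $z^{(2)}$ lie in $L^p$ for $2<p<\infty$. So $\Theta_{12}\in L^{15/11}$ and $W\in L^{5/2}$. As $W$ is bounded, $z\in L^p$ for $p>3$. Hence $\Theta$ and $W^{(2)}$ lie in $L^p$ for $3/2<p<\infty$. Now write
\[
z^{(1)}z^{(2)}=Z^{(1)}Z^{(2)}+W^{(1)}Z^{(2)}+z^{(1)}W^{(2)} .
\]
Each term lies in $L^{6/5}$: the first by Lemma \ref{LZ}, the others by H\"older's inequality with exponents $(\frac52,\frac{30}{13})$ and $(4,\frac{12}7)$. Thus $W\in L^2$. Plancherel's theorem gives $\|\nabla W\|_2\ls\|\Theta\|_2$, and $\nabla Z\in L^2$ by \eqref{Z}.

In $\{x_1<-1\}$ we have $U^{(1)}\ge\frac12$, so $e^{x_1/2}$ is a supersolution for $-\Delta+U\cdot\nabla$. This operator annihilates $\curl V$. The maximum principle and \eqref{V} give $|\curl V|\ls\delta e^{x_1/2}$ there. For $x_1\le-4$, let $B$ be the disc with center $x$ and radius $\rho=|x_1|/2$. The mean value property, after subtracting the Biot-Savart field of $\1_B\curl z$, gives
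\[
|z(x)|\ls\rho^{-2}\int_B(|Z|+|W|)+\rho\sup_B|\curl V|\ls\delta/\rho.\qedhere
\]
\end{proof}

We let the steady flow drift and diffuse by setting $z_s=e^{s(\Delta-\partial_1)}z_0$ for $s\ge0$.

\begin{lemma}\label{Lz}
We have
\begin{equation}\label{z}
|z_s|\ls\delta(1+s+|x|)^{-1/2},\qquad |z_s|\ls\delta(1+s+|x_1|)^{-1}\ \text{ if }x_1\le0,
\end{equation}
and $\|z_s-z_0\|_2^2+\|Z_{\tau+s}-Z_\tau\|_2^2\ls\delta^2s$.
\end{lemma}

\begin{proof}
Since $z_s=Z_{1+s}+e^{s(\Delta-\partial_1)}W$ and $\|W\|_2+\|W\|_\infty\ls\delta$, we have $\|z_s\|_\infty\ls\delta(1+s)^{-1/2}$. Also $z_s(x)=(e^{s\Delta}z_0)(x-se_1)=O(\delta|x-se_1|^{-1/2})$. Together these give the first bound.

Let $x_1\le0$ and $d=s+|x_1|$. In the heat convolution, the region $\{y_1\le-d/2\}$ contributes $O(\delta/(1+d))$ by Lemma \ref{LW}. Its complement contributes $O(\delta e^{-d/16})$. This gives the second bound.

The field $y=z_s-z_0$ solves $\partial_sy=(\Delta-\partial_1)y-\PP(f_1+\Div\Theta)$ with zero data. Hence
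\[
\frac{d}{ds}\|y\|_2^2\ls\|f_1\|_1\|y\|_\infty+\|\Theta\|_2^2\ls\delta^2.
\]
The same argument, with source $-\PP f_\tau$, applies to $Z_{\tau+s}-Z_\tau$.
\end{proof}

Let $\sigma=0$ in Theorems \ref{T1} and \ref{T2}, and $\sigma=1$ in Theorem \ref{T3}. Put
\begin{equation}\label{v}
v=u-U+\sigma(I-S)Z_{1+t},\qquad E_0=\|v(0)\|_2^2 .
\end{equation}
By Lemmas \ref{LW} and \ref{Lz}, $v$ belongs to the energy class in \eqref{class} in both cases.

Given a Lipschitz function $s:[0,T]\to[0,\infty)$ with $|s'|\le1$, define
\[
\B=\{t:s(t)>0\},\quad Y=z_s-z_0-\sigma Z_{1+t+s},\quad b=V+(I-S)Y,\quad w=u-e_1-b .
\]
Then $w$ is in the energy class, $b=z_s-\sigma Z_{1+t+s}$ outside $B_1$, and
\begin{equation}\label{wv}
\|b\|_4\ls\delta,\qquad\|w-v\|_2^2\ls\delta^2s,\qquad\|\nabla(w-v)\|_2\ls\delta\1_\B .
\end{equation}

\begin{lemma}\label{Leq}
For a.e.\ $t$ and all $\zeta\in\V$,
\begin{equation}\label{eq}
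\langle w_t,\zeta\rangle+(\nabla w,\nabla\zeta)+(\partial_1w,\zeta)
=(w\otimes w+b\otimes w+w\otimes b+G,\nabla\zeta)+(f,\zeta),
\end{equation}
where $G$ and $f$ have the following properties.

$(i)$ If $t\in\B$, then $\|G\|_2^2\ls\delta$ and $f=-(1-s')f_{1+s}-\sigma s'f_{1+t+s}$.

$(ii)$ If $t\notin\B$, then $f=0$ and, with $\tau=1+t$,
\[
\|G\|_2^2\ls\sigma\delta^2\tau^{-2/5},\qquad\|G\|_{L^2(x_1\le\tau/2)}^2\ls\sigma\delta^2\tau^{-6/5}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal L=\partial_t+\partial_1-\Delta$. Subtracting the equations for $u$ and $U$ gives \eqref{eq} with the source
\[
-\mathcal LY+\mathcal LSY-\Div(b\otimes b-V\otimes V),
\]
and Lemmas \ref{LZ} and \ref{LW} give
\[
\mathcal LY=\PP\big[(1-s')(f_{1+s}+\Div e^{s(\Delta-\partial_1)}\Theta)-f_1-\Div\Theta+\sigma s'f_{1+t+s}\big].
\]
If $\psi$ is the normalized stream function of $Y$, then $\mathcal LSY=\nabla^\perp\mathcal L(\chi\psi)$. This is the divergence of a tensor supported in $B_1$, with $L^2$ norm $\ls\|Y_t\|_{L^2(B_1)}+\|Y\|_{H^1(B_1)}$.

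In case $(i)$ this norm is $O(\delta)$, so only $f_1$ needs attention. The tensor
\[
H_1=\nabla\Delta^{-1}\big(f_1-F|B_{c_0\lambda}|^{-1}\1_{B_{c_0\lambda}}\big)
\]
satisfies $\|H_1\|_2^2\ls\delta^2|\log\lambda|=\delta$. Since $\zeta=0$ on $K$, we have $(f_1,\zeta)=-(H_1,\nabla\zeta)$, and we include $-H_1$ in $G$.

In case $(ii)$ we have $s=s'=0$ almost everywhere. So $Y=-\sigma Z_\tau$ and $\mathcal LY=0$, and the tensor coming from $SY$ is $O(\sigma\delta/\tau)$. By \eqref{Z},
\[
\|Z_\tau\|_5^2\ls\delta^2\tau^{-2/5},\qquad\|Z_\tau\|_{L^5(x_1\le\tau/2)}^2\ls\delta^2\tau^{-6/5}.
\]
We conclude by H\"older's inequality, because $\|V\|_{10/3}+\|b\|_{10/3}\ls\delta$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

We use small parameters $\eps,\eta\in(0,\frac12)$ and a large parameter $L_0\ge4$. Implicit constants are independent of them until they are fixed. The number $\delta$ is chosen last.

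Let $L=L_0+s(t)$ and $r=L+(|x_1|-2)^+$. Define
\begin{gather*}
\varphi=(1-L^{-3/4})(L/r)^3+r^{-3/4}\quad(x_1\ge0),\qquad\varphi(-x_1)=2-\varphi(x_1),\\
\mu=3(1-L^{-3/4})L^3r^{-4}+\tfrac34r^{-7/4}.
\end{gather*}
A prime on a weight denotes $\partial_1$. Thus $\varphi=1$ for $|x_1|\le2$, and $\varphi'=-\mu$ for $|x_1|>2$. Directly from the formulas,
\begin{equation}\label{wt}
\begin{gathered}
r^{-3/4}\le\varphi\le2,\qquad L^3r^{-4}+r^{-7/4}\ls\mu\ls\varphi/r,\qquad\varphi\ls r\mu\ \text{ for }x_1\ge0,\\
\int_\R\mu\,dx_1\ls1,\qquad|\partial_L\varphi|\ls\mu+L^2r^{-3}.
\end{gathered}
\end{equation}
Put
\[
M=\int\mu|w|^2,\qquad D=\int\varphi|\nabla w|^2+M .
\]
The Poincar\'e inequality in $x_1$ on $\{|x_1|<3\}$ gives
\begin{equation}\label{coer}
D\ls\int\varphi|\nabla w|^2-\int\varphi'|w|^2 .
\end{equation}
Our substitute for Hardy's inequality is the following.

\begin{lemma}\label{hardy}
We have $\int\varphi|b|^2|w|^2\ls L_0^2\delta D$.
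\end{lemma}

\begin{proof}
By \eqref{cap} and \eqref{wv}, the disc $B_1$ contributes $O(\delta D)$. Outside $B_1$ we use \eqref{Z}, \eqref{z} and $r\le L_0(1+s+|x_1|)$. They give $|b|^2\ls L_0\delta^2/r$ for $x_1\ge0$, and $|b|^2\ls L_0^2\delta^2/r^2$ for $x_1\le0$. In both cases $\varphi|b|^2\ls L_0^2\delta^2\mu$ by \eqref{wt}.
\end{proof}

In the next two lemmas we assume that
\begin{equation}\label{H}
\int_{|x_1|\le R}|w|^2\le5\eps R\qquad\text{for all }R\ge L .
\end{equation}
Let $\Sigma_j=\{2^jL\le r<2^{j+1}L\}$ for $j\ge0$. Each $\Sigma_j$ consists of one or two strips of width comparable to $R_j=2^jL$. On each strip, $\mu$ and $\varphi$ are comparable to constants. There \eqref{H} and Ladyzhenskaya's inequality give
\[
\int|w|^4\ls\eps R_j\int\big(|\nabla w|^2+R_j^{-2}|w|^2\big).
\]
Summing over the strips and using \eqref{wt} and \eqref{H}, we obtain
\begin{equation}\label{small}
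M\ls\eps,\qquad\int\mu|w|^4\ls\eps D,\qquad\int r^{-1-\gamma}|w|^2\ls\eps L^{-\gamma}\quad(\gamma>0).
\end{equation}

\begin{lemma}\label{press}
Let $g$ be supported in $\{|x_1|\ge2\}$, with $N=\|g\|_{L^2(1/\mu)}<\infty$, and let $\nabla q=\nabla\Delta^{-1}g$. Then
\begin{gather}
\|\nabla^2q\|_{L^2(1/\varphi)}\ls N,\qquad\|\nabla q\|_{W^{1,\infty}(B_1)}\ls L^{-1/4}N,\qquad|(f_\tau,\nabla q)|\ls\delta N,\label{p1}\\
\int|w|^2|\nabla^2q|\ls\sqrt\eps\,D^{1/2}N.\label{p2}
\end{gather}
\end{lemma}

\begin{proof}
Riesz transforms are bounded on $L^2(\nu)$ for $\nu\in A_2(\R^2)$, with a bound depending only on the $A_2$ constant \cite[Theorem 9.4.6]{Gr}. The weight $r^{3/4}$ is comparable to a multiple of a dilate of $(1+|x_1|)^{3/4}\in A_2$. Hence, uniformly in $L$,
\[
\int\frac{|\nabla^2q|^2}{\varphi}\le\int r^{3/4}|\nabla^2q|^2\ls\int r^{3/4}g^2\ls N^2 .
\]
For every $x$, the Cauchy-Schwarz inequality gives
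\[
\int\frac{|g(y)|\,dy}{1+|x-y|}\ls N\Big(\int_\R\frac{\mu(y_1)\,dy_1}{1+|x_1-y_1|}\Big)^{1/2}\ls N\|\mu\|_{L^2(\R)}^{1/2}\ls L^{-1/4}N .
\]
This proves the second bound in \eqref{p1}, since $g=0$ in $B_2$. It also proves the third, since $(f_\tau,\nabla q)=-(\Delta^{-1}\Div f_\tau,g)$ and $|\Delta^{-1}\Div f_\tau(y)|\ls\delta(1+|y-\tau e_1|)^{-1}$.

For \eqref{p2}, on each $\Sigma_j$ we split $g$ into its part on $\Sigma_{j-1}\cup\Sigma_j\cup\Sigma_{j+1}$ and the rest. By unweighted $L^2$ boundedness, the near parts contribute in total
\[
\ls\Big(\int\mu|w|^4\Big)^{1/2}N\ls\sqrt\eps D^{1/2}N.
\]
If $x\in\Sigma_j$ and $y$ lies in the support of the far part, then $|x_1-y_1|\gtrsim r(x)$. The kernel is $O(|x-y|^{-2})$, so the far part of $\nabla^2q(x)$ is
\[
\ls N\Big(\int_{|x_1-y_1|\gtrsim r(x)}\frac{\mu(y_1)\,dy_1}{|x_1-y_1|^3}\Big)^{1/2}\ls Nr(x)^{-3/2}.
\]
Finally, \eqref{wt} and \eqref{small} give
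\[
\int r^{-3/2}|w|^2\le\Big(\int r^{-7/4}|w|^2\Big)^{1/2}\Big(\int r^{-5/4}|w|^2\Big)^{1/2}\ls\sqrt{\eps M}.\qedhere
\]
\end{proof}

To avoid the pressure on the obstacle, we modify the weighted energy. Let $h=S^*w$, where the adjoint is taken in $L^2_\sigma(\R^2)$. Explicitly,
\[
h=\nabla^\perp\Delta^{-1}\big(\chi\curl w-m\1_{B_1}\big),\qquad m=|B_1|^{-1}\int\chi\curl w .
\]
The source has mean zero. Estimating it directly, or after one integration by parts, gives
\begin{equation}\label{h}
|h|+|x||\nabla h|\ls a|x|^{-2}\quad(|x|\ge2),\qquad a=\min\big(\|w\|_{L^2(B_1)},\|\nabla w\|_{L^2(B_1)}\big).
\end{equation}
Note that $a^2\ls\min(LM,D)$. We also put
\[
\Phi(t)=L_0^2\delta\big(\1_\B(t)+\sigma(1+t)^{-23/20}\big).
\]

\begin{lemma}\label{energy}
Let $\beta(x_1,t)$ be Lipschitz, with $\beta=1$ for $|x_1|\le2$, $0\le\beta\ls\varphi$ and $|\beta'|\ls\mu$. Then
\[
Q_\beta=\|w\|_2^2-\int(1-\beta)|w-h|^2
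\]
satisfies
\begin{equation}\label{Q}
\Big|Q_\beta-\int\beta|w|^2\Big|\ls\sqrt L\,M
\end{equation}
and, for a.e.\ $t$,
\begin{multline}\label{dQ}
\frac{dQ_\beta}{dt}+2\int\beta|\nabla w|^2-\int\beta'|w|^2\\
\le\int\beta_t|w-h|^2+C\big(L_0^{-1/4}+\sqrt\eps+L_0\sqrt\delta\big)D+C\sqrt{\Phi D}.
\end{multline}
\end{lemma}

\begin{proof}
Let $k=(1-\beta)h$, which vanishes in $B_2$. Since $|1-\beta|\ls|x|/(L+|x|)$, \eqref{h} gives
\[
|k|\ls\frac{a}{|x|(L+|x|)},\qquad|\nabla k|\ls\frac{a}{|x|^2r}.
\]
By \eqref{wt}, therefore,
\begin{equation}\label{k}
\|k\|_{L^2(1/\mu)}\ls a,\qquad\|k\|_{L^2(1/\varphi)}+\|\nabla k\|_{L^2(1/\varphi)}+\|k\|_\infty\ls L^{-1/2}a .
\end{equation}
Now $Q_\beta-\int\beta|w|^2=2(k,w)-(k,h)=O(a\sqrt M+a^2/L)$, which proves \eqref{Q}.

Put $\xi=\PP\big((1-\beta)(w-h)\big)$ and $\zeta=w-(I-S)\xi$. The map $w\mapsto\zeta$ is symmetric on $L^2_\sigma(\Omega)$ and bounded on $\V$, and $Q_\beta=(w,\zeta)$. Mollification in time gives
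\[
\frac{dQ_\beta}{dt}=2\langle w_t,\zeta\rangle+\int\beta_t|w-h|^2 .
\]
Let $g=\beta'(w-h)^{(1)}$ and $\nabla q=\nabla\Delta^{-1}g$. Then $\xi=(1-\beta)(w-h)+\nabla q$, so
\[
\zeta=\beta w-\nabla q+k+S\xi .
\]
By \eqref{h}, Lemma \ref{press} applies with $N^2\ls M+a^2/L\ls M$. As $\xi=\nabla q$ in $B_1$, it yields, together with \eqref{k},
\begin{equation}\label{zeta}
\|S\xi\|_{W^{1,\infty}}\ls L^{-1/4}\sqrt M,\qquad\|\nabla\zeta\|_{L^2(1/\varphi)}\ls\sqrt D .
\end{equation}
We now insert $\zeta$ in \eqref{eq}.

\emph{Diffusion and transport.} The part $\nabla q\in H^1(\R^2)$ contributes nothing, because $\Div w=0$. Also $\int|\beta'||w||\nabla w|\ls L^{-1/2}D$. By \eqref{k} and \eqref{zeta},
\[
(\nabla w,\nabla\zeta)+(\partial_1w,\zeta)=\int\beta|\nabla w|^2-\frac12\int\beta'|w|^2+O(L^{-1/4}D).
\]

\emph{The terms with $b$ and $G$.} If $t\notin\B$, then $\varphi\ls L_0(1+t)^{-3/4}$ for $x_1\ge(1+t)/2$. So Lemma \ref{Leq} gives $\int\varphi|G|^2\ls\Phi$ in both of its cases. By Lemma \ref{hardy} and \eqref{zeta}, these terms are $O(L_0\sqrt\delta D+\sqrt{\Phi D})$.

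\emph{The term with $f$.} It involves $f_\tau$ with $\tau\ge1+s$, so that $r\le L_0\tau+|x_1|$. For $x_1\ge0$ we have $\varphi^2/\mu\ls r$. For $x_1\le0$ we have $\varphi^2/\mu\ls r^2\le L_0^2|x-\tau e_1|^2$. Hence $\int\varphi^2|f_\tau|^2/\mu\ls L_0^2\delta^2$, which bounds $(f_\tau,\beta w)$. With \eqref{p1}, \eqref{k} and \eqref{zeta}, we get
\[
|(f,\zeta)|\ls L_0\delta\1_\B\sqrt D\le\sqrt{\Phi D}.
\]

\emph{The nonlinear term.} We have $(w\otimes w,\nabla(\beta w))=\frac12\int\beta'w^{(1)}|w|^2$. This is $O(\sqrt\eps D)$ by \eqref{small}, and so is $(w\otimes w,\nabla^2q)$ by \eqref{p2}. Since $|x|^{-4}\ls L\mu$ for $|x|\ge2$,
\[
|(w\otimes w,\nabla k)|\ls a\|w/r\|_2\sqrt{LM}\ls\sqrt\eps D .
\]
The Sobolev inequality in $B_L$ gives $\|w\|_{L^2(B_1)}^2\ls\|w\|_{L^{16}(B_L)}^2\ls L^{1/4}D$. Thus
\[
|(w\otimes w,\nabla S\xi)|\ls D\sqrt M\ls\sqrt\eps D.
\]
Adding these estimates proves \eqref{dQ}.
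\end{proof}

We now choose $L(t)$. Let $\varphi_*=(1+x_1^+)^{-3/4}$ and $\mu_*=(1+|x_1|)^{-7/4}$.

\begin{proposition}\label{main}
If $\delta$ is smaller than a constant depending only on $\mathcal O$, then the field $v$ in \eqref{v} satisfies
\[
\sup_{t\ge0}\int\varphi_*|v|^2+\int_0^\infty\!\!\int\varphi_*|\nabla v|^2\ls E_0+\sigma,
\qquad\int_0^\infty\!\!\int\mu_*|v|^2<\infty .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the scale.} Fix $T>0$. For $0\le t\le T$ let
\[
\ell(t)=\max\Big\{R\ge2L_0:\ \int_{|x_1|\le R}|v(t)|^2\ge\eps R\Big\},
\]
with $\ell(t)=0$ if there is no such $R$. Since $v\in C([0,T];L^2)$, the function $\ell$ is bounded and upper semicontinuous. Define
\[
L(t)=\max\Big\{L_0,\ \max_{0\le t'\le T}\big(\ell(t')-\eta|t-t'|\big)\Big\},\qquad s=L-L_0 .
\]
Then $L$ is $\eta$-Lipschitz and $L\ge\ell$. Hence $\int_{|x_1|\le R}|v|^2\le2\eps R$ for $R\ge L$. By \eqref{wv}, condition \eqref{H} holds on all of $[0,T]$ once $\delta^2\ll\eps$.

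\emph{Step 2: the energy inequality.} Take $\beta=\varphi$ in Lemma \ref{energy}. Since $M\ls L^{-1}\int\varphi|w|^2$, \eqref{Q} shows that $Q_\varphi$ is comparable to $\int\varphi|w|^2$ for large $L_0$. The derivative $\varphi_t$ vanishes for $|x_1|\le2$ and for a.e.\ $t\notin\B$. By \eqref{wt}, $|\varphi_t|\ls\eta/L$ and
\[
|\varphi_t|\ls\sqrt\eta\,\mu+\eta L^2r^{-3}\1_{\{r\ge L/\sqrt\eta\}} .
\]
We use the first bound for $h$, and the second with \eqref{H} for $w$. This gives
\[
\int|\varphi_t||w-h|^2\ls\sqrt\eta\,M+\eps\eta^2\1_\B .
\]
If $\eta$, $\eps$, $1/L_0$ and $L_0^2\delta$ are small, \eqref{coer} lets us absorb the multiples of $D$ in \eqref{dQ}. Put $X=\int_0^TD\,dt$, which is finite. Integrating in time and using \eqref{wv}, we find
\begin{equation}\label{E}
\sup_{[0,T]}\int\varphi|w|^2+X\ls E_0+\sigma+\delta^2s(0)+(L_0^2\delta+\eps\eta^2)|\B| .
\end{equation}

\emph{Step 3: a large scale forces dissipation.} Call $t_0$ a contact time if $L(t_0)=\ell(t_0)$. For such a time write $\ell=\ell(t_0)\ge2L_0$ and $I=[(t_0-\ell)^+,t_0]$. We claim that
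\begin{equation}\label{pay}
\eps\ell\ls\int_ID\,dt+E_0\1_{\{t_0<\ell\}} .
\end{equation}
Let $\beta=\min\{1,(2-|x_1|/\ell)^+\}$. On $I$ we have $\ell/2\le L\le2\ell$, so Lemma \ref{energy} applies and gives $dQ_\beta/dt\ls D+\Phi$. By \eqref{Q} and \eqref{small}, $Q_\beta$ differs from $\int\beta|w|^2$ by $O(\eps\sqrt\ell)$. By \eqref{wv} and the definition of $\ell$,
\[
\int\beta|w(t_0)|^2\ge\tfrac12\eps\ell-C\delta^2\ell .
\]
Also $\int_I\Phi\le2L_0^2\delta\ell$. If $L_0$ is large and $L_0^2\delta\ll\eps$, it follows that
\[
\eps\ell\ls\int\beta|w(t)|^2+\int_ID\qquad\text{for every }t\in I .
\]
If $t_0\ge\ell$, we average over $t\in I$ and use $\int\beta|w|^2\ls\ell D$. If $t_0<\ell$, we take $t=0$ and use $\|w(0)\|_2^2\ls E_0+\delta^2\ell$. This proves \eqref{pay}.

\emph{Step 4: covering.} Let $t\in\B$, and let $t_0$ attain the inner maximum in the definition of $L(t)$. Then $L(t_0)\le L(t)+\eta|t-t_0|=\ell(t_0)$, so $t_0$ is a contact time. Moreover $t$ lies in the open interval $J(t_0)$ with center $t_0$ and radius $\ell(t_0)/\eta$.

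By Vitali's lemma, there are disjoint intervals $J(t_i)$ whose fivefold enlargements cover $\B$. Each contains the corresponding interval $I$. At most one of them has $t_i<\ell(t_i)$, since such an interval contains $0$. Summing \eqref{pay}, and also applying it at a maximum point of $\ell$ if $\B\ne\emptyset$, gives
\begin{equation}\label{B}
\eta|\B|+\max_{[0,T]}s\ls\eps^{-1}(E_0+X).
\end{equation}
Hence the right side of \eqref{E} is
\[
\ls E_0+\sigma+\Big(\frac{L_0^2\delta}{\eps\eta}+\eta\Big)(E_0+X).
\]
We fix $\eta,\eps,L_0$, and then take $\delta$ small, so that $X$ is absorbed and all earlier conditions hold. These choices depend only on $\mathcal O$. We conclude that
\[
\sup_{[0,T]}\int\varphi|w|^2+X+|\B|+\max_{[0,T]}s\ls E_0+\sigma .
\]
As $\varphi_*\ls\varphi$, this and \eqref{wv} give the first assertion on $[0,T]$. Finally, $\int\mu_*|v|^2\ls D$ off $\B$, and $\int\mu_*|v|^2\ls E_0+\sigma$ on $\B$. All bounds are independent of $T$.
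\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.}
Take $\sigma=0$ in Proposition \ref{main} and undo the scaling.\hfill$\square$

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{S4}

Constants may now depend on $\lambda$ and on the solution. We apply Lemma \ref{Leq} with $s\equiv0$. Thus $w=v$ and $b=V-\sigma(I-S)Z_\tau$, where $\tau=1+t$. By Proposition \ref{main}, the functions
\[
M_*=\int\mu_*|v|^2,\qquad D_*=M_*+\int\varphi_*|\nabla v|^2
\]
are integrable on $(0,\infty)$, while $M_*$ and $\int\varphi_*|v|^2$ are bounded. By \eqref{Z}, $\|Z_\tau\|_\infty+\|\nabla Z_\tau\|_2\to0$. So it suffices to show that $\|v\|_\infty+\|\nabla v\|_2\to0$. From \eqref{Smith}, \eqref{V} and \eqref{Z},
\begin{equation}\label{b}
|b|\ls\jx^{-1/2},\qquad|\nabla b|\ls\jx^{-15/16}.
\end{equation}

\begin{lemma}\label{growth}
We have $\|v\|_2^2\ls\tau^{3/4}$ and $\int_0^\infty\tau^{-3/4}\|\nabla v\|_2^2\,dt<\infty$.
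\end{lemma}

\begin{proof}
Testing \eqref{eq} with $v$ gives
\[
\frac d{dt}\|v\|_2^2+\|\nabla v\|_2^2\le C\int\jx^{-1}|v|^2+C\tau^{-2/5}
\le\frac{\|v\|_2^2}{2\tau}+C\tau^{3/4}M_*+C\tau^{-2/5}.
\]
For the last step, split the integral where $|x_1|$ equals a large multiple of $\tau$. Now multiply by $\tau^{-3/4}$ and integrate.
\end{proof}

\begin{lemma}\label{vort}
The vorticity $\omega=\curl v$ satisfies $\int_{x_1>R}\omega^2\ls\min(R,t)^{-1/8}$ for $R\ge3$ and $t\ge1$.
\end{lemma}

\begin{proof}
Outside $B_1$,
\[
\omega_t+u\cdot\nabla\omega-\Delta\omega=-\Div\mathcal R,\qquad
\mathcal R=v\curl b-\sigma(V\curl Z_\tau+Z_\tau\curl b).
\]
Let $\theta=\min\{1,(x_1-2)^+\}\min(|x_1|,\tau)^{1/16}$ and $\mathcal E=\|\theta\omega\|_2^2$. Then
\[
\frac12\frac{d\mathcal E}{dt}+\|\nabla(\theta\omega)\|_2^2
=\int\omega^2\big(\theta\theta_t+\theta'^2+u^{(1)}\theta\theta'\big)+\int\theta\mathcal R\cdot\big(\nabla(\theta\omega)+\omega\nabla\theta\big).
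\]
We have $\theta\theta_t\ls\tau^{-3/4}$ and $|\theta'|+\theta|\theta'|\ls\varphi_*$, and $u-v$ is bounded.

Ladyzhenskaya's inequality gives $\|\varphi_*^{1/2}v\|_4^4\ls D_*$. So the cubic term satisfies
\begin{align*}
\int\omega^2|v|\theta|\theta'|
&\ls\|\varphi_*^{1/2}\omega\|_2\|\varphi_*^{1/2}v\|_4\|\theta\omega\|_4\\
&\ls D_*^{3/4}\mathcal E^{1/4}\|\nabla(\theta\omega)\|_2^{1/2}.
\end{align*}
By \eqref{b} and \eqref{Z},
\begin{align*}
\|\theta\mathcal R\|_2^2
&\ls M_*+\tau^{1/8}\Big(\|V\|_{10/3}^2\|\nabla Z_\tau\|_5^2+\int\jx^{-15/8}|Z_\tau|^2\Big)\\
&\ls M_*+\tau^{1/8}\big(\tau^{-7/5}+\tau^{-11/8}\big).
\end{align*}
Young's inequality and Lemma \ref{growth} now give $d\mathcal E/dt\le\gamma(t)(1+\mathcal E)$ with $\gamma\in L^1(0,\infty)$. Since $\mathcal E(1)<\infty$, the function $\mathcal E$ is bounded on $[1,\infty)$.
\end{proof}

\noindent\textbf{Proof of Theorems \ref{T2} and \ref{T3}.}
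Put $y=\|\nabla v\|_2^2=\|\omega\|_2^2$. By Lemma \ref{vort},
\[
\int_t^{t+1}y\ls R^{3/4}\int_t^{t+1}D_*+\min(R,t)^{-1/8}.
\]
Letting $t\to\infty$ and then $R\to\infty$, we get
\begin{equation}\label{avg}
\lim_{t\to\infty}\int_t^{t+1}y=0 .
\end{equation}

Next let $n(t)=\sup_x\|v(t)\|_{L^4(x+B_1)}$, and let $R,t\ge8$. For $x_1\ge R$ put $\rho=\frac12\min(x_1,t)$. Proposition \ref{main} and Lemma \ref{growth} give $\|v\|_{L^2(x+B_\rho)}^2\ls\rho^{3/4}$. By the Sobolev inequality, the interior div-curl estimate and Lemma \ref{vort},
\[
\|v\|_{L^{64}(x+B_{\rho/2})}\ls\rho^{1/32}\big(\|\omega\|_{L^2(x+B_\rho)}+\rho^{-1}\|v\|_{L^2(x+B_\rho)}\big)\ls\rho^{-1/32}.
\]
In the half-plane $\{x_1<R+1\}$, Ladyzhenskaya's inequality gives $\int|v|^4\ls R^{3/4}y$. Therefore
\begin{equation}\label{n}
n^4\ls\min(R,t)^{-1/8}+R^{3/4}y .
\end{equation}

Let $A$ and $\PP_\Omega$ be the Stokes operator and the Leray projector of $\Omega$. From here on, norms refer to $\Omega$. We use the standard estimate $\|\nabla^2v\|_2\ls\|Av\|_2+\|\nabla v\|_2$. The equation reads
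\[
v_t+Av=-\PP_\Omega\mathcal N,\qquad\mathcal N=(e_1+b+v)\cdot\nabla v+v\cdot\nabla b+\Div G .
\]
The formula for $G$ in the proof of Lemma \ref{Leq}, together with \eqref{Z}, shows that $\|\Div G\|_2\to0$. We apply Ladyzhenskaya's inequality to $\nabla v$ on a cover of $\Omega$ by $\Omega\cap B_2$ and unit discs. With \eqref{b}, this gives
\begin{equation}\label{N}
\|\mathcal N\|_2^2\ls y+n^2y^{1/2}\big(y^{1/2}+\|Av\|_2\big)+M_*+o(1).
\end{equation}
Since $n^4\ls1+y$ by \eqref{n}, testing with $Av$ yields
\[
\frac{dy}{dt}+\frac12\|Av\|_2^2\ls(1+y)y+M_*+o(1).
\]
By \eqref{avg} and the uniform Gronwall lemma, $y\to0$ and $\int_t^{t+1}\|Av\|_2^2\to0$. Then $n\to0$ by \eqref{n}, and $\int_t^{t+1}\|\mathcal N\|_2^4\to0$ by \eqref{N}.

Agmon's inequality gives $\|e^{-t'A}\|_{L^2\to L^\infty}\ls t'^{-1/2}$ for $0<t'\le1$. Also $\|e^{-A}v-v\|_2+\|\nabla e^{-A}v\|_{H^1}\ls y^{1/2}$, so the local Sobolev inequality gives $\|e^{-A}v\|_\infty\ls n+y^{1/2}$. By Duhamel's formula and H\"older's inequality,
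\[
\|v(t+1)\|_\infty\ls n(t)+y(t)^{1/2}+\Big(\int_t^{t+1}\|\mathcal N\|_2^4\Big)^{1/4}\longrightarrow0 .
\]
This proves \eqref{conv} for both $\sigma=0$ and $\sigma=1$.\hfill$\square$

\end{document}
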